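\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{A short proof of the Goldstein singularity\\ for the stationary Prandtl equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Dalibard and Masmoudi on the stationary Prandtl equation with constant adverse pressure gradient: the flow separates at a finite point $x^*$, and the wall shear is equivalent to $C\sqrt{x^*-x}$ with $C>0$. The proof applies to every nondecreasing inflow profile $u_0$ in Oleinik's class such that $u_0''\le1$, with no smallness or preparation assumption. It has two ingredients: a pair of explicit barriers for the linear equation satisfied by $1-u_{yy}$, and the classical weak Harnack inequality.
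\end{abstract}

\tableofcontents

\section{Introduction}

When the viscosity of a fluid is small, its effect is expected to be confined to a thin layer along the walls, where the velocity drops from the value given by the Euler equations to zero. Prandtl \cite{Prandtl} derived the equations of this layer. If the pressure increases in the direction of the flow, the fluid closest to the wall slows down, and the layer may separate from the wall. This paper is about the way in which a stationary layer approaches separation.

We take the pressure gradient equal to $1$, so that the system reads
\begin{equation}\label{P}\tag{P}
\begin{gathered}
uu_x+vu_y-u_{yy}=-1,\qquad u_x+v_y=0,\qquad x>0,\ y>0,\\
u_{|x=0}=u_0,\qquad u_{|y=0}=v_{|y=0}=0,\qquad \lim_{y\to\infty}u(x,y)=u_E(x):=\sqrt{2(x_0-x)},
\end{gathered}
\end{equation}
where $x_0>0$. The wall shear and its initial value are denoted by
\[
\lambda(x):=u_y(x,0),\qquad \lambda_0:=u_0'(0).
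\]

\subsection{Setting of the problem and earlier results}

We call $u_0$ \emph{admissible} if $u_0\in C^{2,\alpha}_b([0,\infty))$ for some $\alpha>0$, $u_0>0$ on $(0,\infty)$, and
\[
u_0(0)=0,\qquad u_0'(0)>0,\qquad \lim_{y\to\infty}u_0(y)=u_E(0),\qquad u_0''(y)-1=O(y^2)\ \text{ as }y\to0 .
\]
Local solutions are provided by \cite[Theorem 2.1.1]{OS}, which we use in the same form as \cite{DM,SWZ}.

\begin{proposition}[Oleinik]\label{prop:Oleinik}
If $u_0$ is admissible, then for some $X\in(0,x_0]$ the system \eqref{P} has a solution on $[0,X)\times[0,\infty)$ with the following properties.
\begin{itemize}
\item The functions $u,u_x,u_y,u_{yy},v$ are continuous on $[0,X)\times[0,\infty)$, and $u>0$ for $y>0$.
\item For each $X'<X$, the functions $u,u_y,u_{yy}$ are bounded on $[0,X']\times[0,\infty)$, and $u_y$ has a positive lower bound near $[0,X']\times\{0\}$.
\end{itemize}
\end{proposition}

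From now on $(u,v)$ is a maximal solution in this class, and $[0,x^*)$ is its interval of existence.

The law $\lambda(x)\sim C\sqrt{x^*-x}$ was predicted on formal grounds by Goldstein \cite{Goldstein} and Landau \cite[\S40]{LL}; see also Stewartson \cite{Stewartson}. Early rigorous results on the existence of a separation point are due to Matsui and Shirota \cite{MS}, and a result of Caffarelli and E is announced in \cite{E}.

The first proof of the square-root law was given by Dalibard and Masmoudi \cite{DM}, for well-prepared data with small $\lambda_0$. They rescale the solution by $\lambda(x)$, build a high order approximate solution, and control the remainder by a bootstrap argument which couples weighted energy estimates with the maximum principle. Shen, Wang and Zhang \cite{SWZ} then proved separation for a wider class of data, with the upper bound $\lambda(x)\le C(x^*-x)^{1/4}$. Recently, Duong, Ghoul, Iyer and Maekawa \cite{DGIM} constructed solutions with $\lambda(x)\sim C(x^*-x)^{k/2}$ for each integer $k\ge1$, and proved that their solution with $k=1$ is stable. This gives a second proof of the square-root law for prepared data. It rests on a spectral decomposition, modulation equations, semigroup estimates and a pointwise bootstrap.

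\subsection{Main result}

We make two assumptions on the admissible profile $u_0$:
\begin{itemize}
\item[(A1)] $u_0'\ge0$ on $[0,\infty)$;
\item[(A2)] $u_0''\le1$ on $[0,\infty)$.
\end{itemize}
Since $u_0''$ is bounded and $u_0''-1=O(y^2)$, we may then fix $A\ge1$ such that
\begin{equation}\label{def:A}
0\le 1-u_0''(y)\le Ay^2\qquad\text{for all }y\ge0 .
\end{equation}

\begin{theorem}\label{thm:main}
Let $u_0$ be admissible and satisfy (A1) and (A2).
\begin{enumerate}[(i)]
\item We have $x^*<x_0$, and $\lambda(x)^2\le4A(x^*-x)$ on $[0,x^*)$.
\item There is a constant $C_*>0$, depending on $u_0$, such that
\[
\lambda(x)\sim C_*\sqrt{x^*-x}\qquad\text{as }x\to x^*.
\]
Moreover $u(x,y)=\lambda(x)y+\frac12y^2-\frac1{48}C_*^2y^4+o(y^4)$ as $(x,y)\to(x^*,0)$.
\item There is $\kappa\ge1$, depending only on $A$, with the following property. If $\ell:=\kappa\sqrt{\lambda_0}$ satisfies
\begin{equation}\label{hyp:mass}
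\ell\le\frac1{8\sqrt A}\qquad\text{and}\qquad\int_\ell^{2\ell}(1-u_0'')\,dy\ge\frac{\ell^3}{A},
\end{equation}
then $x^*\le\kappa^4\lambda_0^2$.
\end{enumerate}
\end{theorem}

Theorem 1 of \cite{DM} is stated for admissible data under three hypotheses (we refer to the arXiv version throughout). The first two are:
\begin{itemize}
\item[(H1)] $u_0$ is of class $C^7$ and increasing, and $\lambda_0>0$;
\item[(H2)] $0\le1-u_0''\le C_0\min(y^2,1)$, $\ C_0^{-1}\le-u_0^{(4)}(0)\le C_0$, and $\|u_0\|_{W^{7,\infty}}\le C_0$.
\end{itemize}
The third one, (H3), requires $u_0$ to be close to an explicit polynomial of degree $11$ on $[0,\lambda_0^{3/7}]$. We recover the full conclusion of that theorem without it.

\begin{corollary}[The theorem of Dalibard and Masmoudi]\label{cor:DM}
For every $C_0$ there are $\eps_0,C_1>0$ such that, if $u_0$ is admissible and satisfies (H1), (H2) and $\lambda_0<\eps_0$, then $x^*\le C_1\lambda_0^2$, and $\lambda(x)\sim C_*\sqrt{x^*-x}$ as $x\to x^*$ for some $C_*>0$.
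\end{corollary}

\begin{remark}
The solutions of \cite{DGIM} with $k\ge2$ show that (ii) does not hold for all admissible data. The papers \cite{DM,DGIM} also contain quantitative estimates on the remainders in their expansions, which we do not pursue here.
\end{remark}

The proof studies a single function, $q=1-u_{yy}$. It solves a linear parabolic equation, and the ratio $4q/y^2$ at the wall gives $-(\lambda^2)'$. The square-root law therefore follows if $q/y^2$ has a positive limit at $(x^*,0)$. We show that $y^2$ is a super-solution of the equation for $q$, and we exhibit a sub-solution which is equivalent to $y^2$ at $(x^*,0)$. A boundary Harnack argument then gives the limit. No approximate solution, modulation equation, spectral analysis or bootstrap is involved.

Several elements come from earlier work. The use of the maximum principle in von Mises variables goes back to Oleinik \cite{OS}. The equation for $q$ and the preservation of its sign appear in \cite[Section 3]{DM} and in \cite[Section 5]{SWZ}. A bound $q\le Cy^2$ near the wall is one of the estimates in the bootstrap of \cite{DM}, and $q$ is also a central quantity in \cite{DGIM}, where comparison arguments with the diffusion coefficient frozen at the solution are used as well. The way we pass from barriers and the Harnack inequality to a boundary limit is modelled on Krylov's boundary estimate \cite{Krylov}; see \cite[Theorem 9.31]{GT}. To our knowledge, the two barriers and the reduction of the square-root law to such an argument are new. Apart from Proposition \ref{prop:Oleinik}, we only quote classical interior results on uniformly parabolic equations.

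Section \ref{sec:strategy} states the intermediate results and deduces Theorem \ref{thm:main} and Corollary \ref{cor:DM} from them. The remaining sections prove these intermediate results.

\section{Strategy of proof}\label{sec:strategy}

\subsection{Von Mises variables and the linearized equation}

Set
\[
\psi:=\int_0^yu(x,z)\,dz,\qquad w:=u^2,\qquad q:=1-u_{yy}.
\]
Both $(x,y)$ and $(x,\psi)$ are coordinates on $[0,x^*)\times[0,\infty)$, and we use the same letter for a function in either system. We write $D$ for the $x$ derivative at fixed $\psi$. Since $\psi_x=-v$ and $\psi_y=u$,
\[
D=\p_x+\frac vu\,\p_y,\qquad \p_\psi=\frac1u\,\p_y .
\]
Thus $w_\psi=2u_y$ and $uw_{\psi\psi}=2u_{yy}$, and \eqref{P} becomes
\begin{equation}\label{eq:vM}
Dw=\sqrt w\,w_{\psi\psi}-2=-2q .
\end{equation}
By interior Schauder estimates, $w$ is smooth for $0<x<x^*$, $\psi>0$. Differentiating \eqref{eq:vM} with respect to $x$ and to $\psi$, we find
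\begin{equation}\label{eq:L}
\cL q=0,\qquad \cL u_y=0,\qquad\text{where}\quad \cL f:=Df-uf_{\psi\psi}-\frac{u_{yy}}{u^2}f .
\end{equation}
We regard $\cL$ as a linear operator with given coefficients. By a \emph{super-solution} in a region we mean a continuous function $f$ such that $Df,f_\psi,f_{\psi\psi}$ are locally bounded where $x>0$ and $\psi>0$, and $\cL f\ge0$ almost everywhere. \emph{Sub-solutions} are defined by the opposite inequality.

Equation \eqref{P} also gives $q=0$ on the wall, and $(v/u)_y=q/u^2$. As $v$ and $v_y=-u_x$ vanish on the wall, $v/u\to0$ when $y\to0$. Hence
\begin{equation}\label{eq:Dy}
Dy=\frac vu=\int_0^y\frac q{u^2}\,dz .
\end{equation}

The link between $q$ and the wall shear is the following.

\begin{lemma}\label{lem:wall}
Let $I\subset[0,x^*)$ be an interval and $\delta>0$. If $my^2\le q\le My^2$ for $x\in I$ and $y\le\delta$, then $\lambda$ is locally Lipschitz on $I$, and $4m\le-(\lambda^2)'\le4M$ almost everywhere on $I$.
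\end{lemma}

\begin{proof}
Since $u=\lambda y+O(y^2)$, we have $w/(2\psi)\to\lambda$ and $y^2/\psi\to2/\lambda$ as $\psi\to0$, locally uniformly in $x$. Integrate $Dw=-2q$ at fixed $\psi$ over $[x_1,x_2]\subset I$, divide by $2\psi$, and let $\psi\to0$. This gives
\[
\int_{x_1}^{x_2}\frac{2m}\lambda\,dx\le\lambda(x_1)-\lambda(x_2)\le\int_{x_1}^{x_2}\frac{2M}\lambda\,dx .
\]
The claim follows, because $\lambda$ is continuous and positive.
\end{proof}

\subsection{Sub- and super-solutions}

For the shear flow $u=\lambda y+y^2/2$ with constant $\lambda$, the functions $y^2$ and $(u_y-\lambda)^2$ coincide, and they lie in the kernel of $\cL$. For the actual solution they differ, and each yields one barrier. The first one needs no correction.

\begin{proposition}\label{prop:super}
The function $y^2$ is a super-solution in $[0,x^*)\times[0,\infty)$, and in this whole region
\[
u_y\ge0,\qquad 0\le q\le Ay^2 .
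\]
\end{proposition}

By Lemma \ref{lem:wall}, it follows that $\lambda$ is locally Lipschitz and
\begin{equation}\label{est:lambda}
0\le-(\lambda^2)'\le4A\qquad\text{almost everywhere on }[0,x^*).
\end{equation}
Set $y_*:=1/(2\sqrt A)$. For $y\le y_*$ we have $0\le q\le1/4$, and therefore
\begin{equation}\label{est:u}
\begin{aligned}
&\tfrac34\le u_{yy}\le1, &\qquad& \lambda y+\tfrac38y^2\le u\le\lambda y+\tfrac12y^2,\\
&\tfrac34y\le u_y-\lambda\le y, && \tfrac12\lambda y^2+\tfrac18y^3\le\psi\le\tfrac12\lambda y^2+\tfrac16y^3 .
\end{aligned}
\end{equation}
In particular $u_E(x)\ge u(x,y_*)\ge\frac38y_*^2$ for all $x<x^*$, so that
\begin{equation}\label{est:x*}
x^*<x_0 .
\end{equation}
The solution can then only stop because the wall shear vanishes. This continuation criterion is known (see \cite[Section 3]{SWZ}); we prove it in Appendix \ref{app} for completeness.

\begin{lemma}\label{lem:cont}
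We have $\lambda(x)\to0$ as $x\to x^*$.
\end{lemma}

The second barrier is
\[
\Phi:=(u_y-\lambda)^2\exp\Big(K\big(\psi^{1/3}+\sqrt\lambda\,\big)\Big),\qquad K:=500A .
\]

\begin{proposition}\label{prop:sub}
In the region where $\lambda(x)\le1$ and $y\le y_*$, the function $\Phi$ is a sub-solution, and
\begin{equation}\label{est:Phi}
\tfrac12y^2\le\Phi\le e^{2K}y^2,\qquad \frac{2\Phi_y}{\Phi}\ge\frac3y .
\end{equation}
Moreover $\Phi/y^2\to1$ as $(x,y)\to(x^*,0)$.
\end{proposition}

The main error term in $\cL(u_y-\lambda)^2$ is proportional to $\lambda'$, and so is the derivative of the factor $e^{K\sqrt\lambda}$ which helps to absorb it. For this reason we need no a priori lower bound on $\lambda$.

\subsection{Propagation of positivity up to the wall}

The last tool is a Hopf lemma which is uniform up to separation, at the natural scale $x\sim r^4$, $y\sim r$ of the equation.

\begin{proposition}\label{prop:Hopf}
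There is $c_0>0$, depending only on $A$, with the following property. Let $0<r\le y_*/4$ and $x_1\ge0$ satisfy $x_1+r^4\le x^*$ and $\lambda(x_1)\le r$. Let $f$ be a nonnegative super-solution in $\{x_1\le x<x_1+r^4,\ 0\le y\le4r\}$. Then
\[
\frac{f(x,y)}{y^2}\ge\frac{c_0}{r^3}\int_r^{2r}f(x_1,z)\,dz\qquad\text{for }\ x_1+\frac{r^4}2\le x<x_1+r^4,\quad 0<y\le\frac r4 ,
\]
where $f$ is written in the variables $(x,y)$.
\end{proposition}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) follows from \eqref{est:lambda}, \eqref{est:x*} and Lemma \ref{lem:cont}.

For (ii), let $m$ and $M$ be the lower and upper limits of $q/y^2$ as $(x,y)\to(x^*,0)$, so that $0\le m\le M\le A$. Put
\[
Q_r:=\{x^*-r^4\le x<x^*,\ 0\le y\le4r\}.
\]
By (i), $\lambda(x^*-r^4)\le2\sqrt A\,r^2\le r$ for small $r$. For such $r$, Proposition \ref{prop:Hopf} shows that every nonnegative super-solution $f$ in $Q_r$ satisfies
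\begin{equation}\label{est:liminf}
\liminf_{(x,y)\to(x^*,0)}\frac f{y^2}\ge\frac{c_0}{r^3}\int_r^{2r}f(x^*-r^4,z)\,dz .
\end{equation}

Since $u$ is bounded, $q(x,\cdot)$ does not vanish identically for any $x$. By the strong maximum principle, $q>0$ for $x>0$, $y>0$. Taking $f=q$ in \eqref{est:liminf}, we obtain $m>0$.

Now let $0<\eps<m$, and consider
\[
f_1:=(M+\eps)y^2-q,\qquad f_2:=q-(m-\eps)\Phi .
\]
By Propositions \ref{prop:super} and \ref{prop:sub}, both are super-solutions near $(x^*,0)$, and both $f_1/y^2$ and $f_2/y^2$ have lower limit $\eps$ at that point. Also $(f_1+f_2)/y^2\to M-m+2\eps$. So if $r$ is small enough, then
\[
f_1\ge0,\qquad f_2\ge0,\qquad f_1+f_2\ge(M-m)y^2\qquad\text{in }Q_r .
\]
Adding the inequalities \eqref{est:liminf} for $f_1$ and $f_2$ gives $2\eps\ge c_0(M-m)$. As $\eps$ is arbitrarily small, $M=m$.

Thus $q/y^2\to m>0$ at $(x^*,0)$. Lemmas \ref{lem:wall} and \ref{lem:cont} yield $\lambda(x)^2\sim4m(x^*-x)$. This is the square-root law with $C_*=2\sqrt m$. The expansion of $u$ follows by integrating $u_{yy}=1-q$ twice.

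For (iii), choose $\kappa\ge1$ with $\kappa^4\ge A/c_0$, and suppose that $x^*>\kappa^4\lambda_0^2=\ell^4$. Since $\lambda_0\le\ell^2\le\ell\le y_*/4$, we can apply Proposition \ref{prop:Hopf} with $f=q$, $x_1=0$ and $r=\ell$. By \eqref{hyp:mass}, it gives $q\ge c_0y^2/A$ for $\ell^4/2\le x<\ell^4$ and $y\le\ell/4$. Lemma \ref{lem:wall} and \eqref{est:lambda} then imply
\[
\lambda_0^2\ge\frac{4c_0}A\cdot\frac{\ell^4}2\ge2\lambda_0^2,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DM}]
Hypotheses (H1) and (H2) imply (A1), (A2), $C_0\ge1$, and \eqref{def:A} with $A=2C_0$. It remains to check \eqref{hyp:mass}. The function $1-u_0''$ and its derivative vanish at $0$, so Taylor's formula gives
\[
1-u_0''(y)\ge\frac{y^2}{2C_0}-\frac{C_0y^3}6\ge\frac{y^2}{4C_0}\qquad\text{for }y\le C_0^{-2}.
\]
If $\lambda_0$ is small in terms of $C_0$, then $\ell\le1/(8\sqrt A)$ and $2\ell\le C_0^{-2}$. Hence $\int_\ell^{2\ell}(1-u_0'')\ge7\ell^3/(12C_0)\ge\ell^3/A$.
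\end{proof}

\begin{remark}
The corollary remains true if the $W^{7,\infty}$ bound in (H2) is dropped and (H3) is assumed instead. This variant matters, because the coefficient of $y^7$ in (H3) is of order $1/\lambda_0$. Indeed, (H3) implies that for $y\le\lambda_0^{3/7}$,
\[
R(y):=\lambda_0y+\frac{y^2}2-u_0(y)=-u_0^{(4)}(0)\frac{y^4}{24}+O\Big(\frac{y^7}{\lambda_0}+\frac{y^8}{\lambda_0^{3/2}}+\frac{y^{10}}{\lambda_0^2}+\frac{y^{11}}{\lambda_0^3}\Big).
\]
On $[\ell,2\ell]$ the error is $O(\sqrt{\lambda_0}\,\ell^4)$, with a constant depending only on $C_0$. As $R''=1-u_0''\ge0$,
\[
\frac\ell2\int_\ell^{2\ell}R''\ge R(\ell)-2R\Big(\frac{3\ell}2\Big)+R(2\ell)\ge\Big(\frac{55}{192\,C_0}-O(\sqrt{\lambda_0})\Big)\ell^4 .
\]
So \eqref{hyp:mass} again holds with $A=2C_0$ when $\lambda_0$ is small.
\end{remark}

\subsection{Plan of the remaining sections}

Propositions \ref{prop:super} and \ref{prop:sub} are proved in Section \ref{sec:barriers}, Proposition \ref{prop:Hopf} in Section \ref{sec:Hopf}, and Lemma \ref{lem:cont} in Appendix \ref{app}. The proof of Proposition \ref{prop:super} uses none of the other three statements, and that of Lemma \ref{lem:cont} uses only Proposition \ref{prop:super} and its consequences \eqref{est:lambda}--\eqref{est:x*}.

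\section{Construction of the sub- and super-solutions}\label{sec:barriers}

\subsection{Maximum principle}

We first check that the singularity of $\cL$ at the wall does not affect the maximum principle before separation.

\begin{lemma}\label{lem:max}
Let $0\le x_1<x_2<x^*$ and $0<\Psi\le\infty$. Let $f$ be continuous and bounded from below on the closure of $\Omega:=\{x_1<x\le x_2,\ 0<\psi<\Psi\}$, with $Df,f_\psi,f_{\psi\psi}$ locally bounded in $\Omega$. Assume that $\cL f\ge0$ almost everywhere on $\{f<0\}$, and that $f\ge0$ for $x=x_1$, for $\psi=0$, and for $\psi=\Psi$ if $\Psi$ is finite. Then $f\ge0$ in $\Omega$.
\end{lemma}

\begin{proof}
The constants in this proof may depend on $u$ and $x_2$. For $x\le x_2$, the functions $u_{yy}$ and $Dw=-2q$ are bounded. In particular, the convergence of $w$ to $u_E^2>0$ as $\psi\to\infty$ is uniform in $x\le x_2$. Since $w_\psi=2u_y$ has a positive lower bound near the wall, we get $u^2\ge c\min(\psi,1)$. For $S:=e^{Nx}(1+\psi^{1/4})$ we have
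\[
e^{-Nx}\cL S=\Big(N-\frac{u_{yy}}{u^2}\Big)(1+\psi^{1/4})+\frac3{16}u\psi^{-7/4}.
\]
Near $\psi=0$ the last term is at least $c\psi^{-5/4}$, while $|u_{yy}|/u^2\le C/\psi$. Away from $\psi=0$, $u_{yy}/u^2$ is bounded. Hence $\cL S\ge0$ if $N$ is large.

Let $\eps>0$, and let $n:=\max(-f-\eps S,0)$. This function is supported in a compact subset of $\Omega$, on which the coefficients of $\cL$ are smooth. On $\{n>0\}$ we have $\cL(f+\eps S)\ge0$. Multiplying by $n$ and integrating by parts, we obtain
\[
\frac12\frac d{dx}\int n^2\,d\psi+\int un_\psi^2\,d\psi\le\int\Big(\frac{u_{\psi\psi}}2+\frac{u_{yy}}{u^2}\Big)n^2\,d\psi .
\]
By Gronwall's lemma $n=0$. We conclude by letting $\eps\to0$.
\end{proof}

\subsection{The super-solution: proof of Proposition \ref{prop:super}}

The functions $u_y$ and $q$ are nonnegative at $x=0$ and on the wall. By \eqref{eq:L} and Lemma \ref{lem:max}, they are nonnegative everywhere.

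Next, $y_\psi=1/u$ gives $u(y^2)_{\psi\psi}=2/u-2yu_y/u^2$, so that
\[
\cL(y^2)=2y\,Dy+\frac{2(yu_y-u)-y^2u_{yy}}{u^2}.
\]
Omitting the variable $x$, we have $yu_y-u=\int_0^yz(1-q(z))\,dz$. The numerator above is therefore equal to $y^2q-2\int_0^yzq(z)\,dz$. Using \eqref{eq:Dy}, we arrive at
\begin{equation}\label{eq:Ly2}
\cL(y^2)=\frac{y^2q}{u^2}+2\int_0^y\Big(\frac y{u(z)^2}-\frac z{u(y)^2}\Big)q(z)\,dz .
\end{equation}
The right-hand side is nonnegative, because $q\ge0$, $z\le y$ and $u(z)\le u(y)$. So $y^2$ is a super-solution. Finally, Lemma \ref{lem:max} applied to $Ay^2-q$ gives $q\le Ay^2$, thanks to \eqref{def:A}.\qed

\subsection{The sub-solution: proof of Proposition \ref{prop:sub}}

Write $\Phi=\theta^2e^E$, with $\theta:=u_y-\lambda$ and $E:=K(\psi^{1/3}+\sqrt\lambda)$. In the region considered, $0\le E\le2K$ and $E_y\ge0$, while \eqref{est:u} gives
\[
\tfrac34y\le\theta\le y,\qquad \frac{4u_{yy}}\theta\ge\frac3y .
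\]
This proves \eqref{est:Phi}. We also have $0\le y-\theta\le Ay^3$, and $E\to0$ at $(x^*,0)$ by Lemma \ref{lem:cont}. Hence $\Phi/y^2\to1$.

It remains to prove that $\cL\Phi\le0$. Put $\sigma:=\lambda+y\le2$. We shall use the following consequences of \eqref{est:u}:
\begin{equation}\label{est:sigma}
u\ge\tfrac38y\sigma\ge\tfrac3{16}y\sigma^2,\qquad uy\le4\psi,\qquad \psi\le\sigma^3 .
\end{equation}

\medskip
\noindent\textit{First step: the error made by $\theta^2$.}
Since $\cL u_y=0$, we have $D\theta-u\theta_{\psi\psi}=u_yu_{yy}/u^2-\lambda'$. Also $\theta_\psi=u_{yy}/u$ and $2\theta u_y-\theta^2=u_y^2-\lambda^2$. Therefore
\[
\cL(\theta^2)=-2\lambda'\theta+\frac{u_{yy}}{u^2}\big(u_y^2-\lambda^2-2uu_{yy}\big).
\]
Now $u_y^2-\lambda^2=2\int_0^yu_yu_{yy}\le2u$, so the expression in parentheses is at most $2qu$. Thus
\[
\frac{\cL(\theta^2)}{\theta^2}\le\frac{2|\lambda'|}\theta+\frac{2q}{u\theta^2}\le\frac{3|\lambda'|}y+\frac{4A}u .
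\]
By \eqref{est:sigma}, the last term is at most $22A/(y\sigma^2)$. If $y\ge\sqrt\lambda$, then $3|\lambda'|/y\le3|\lambda'|/\sqrt\lambda$. If $y\le\sqrt\lambda$, then $\sigma^2\le4\lambda$, and \eqref{est:lambda} gives $3|\lambda'|\le6A/\lambda\le24A/\sigma^2$. In both cases
\begin{equation}\label{est:theta}
\frac{\cL(\theta^2)}{\theta^2}\le\frac{3|\lambda'|}{\sqrt\lambda}+\frac{46A}{y\sigma^2}.
\end{equation}

\medskip
\noindent\textit{Second step: the exponential factor absorbs the error.}
We use the product rule
\begin{equation}\label{eq:product}
\cL(fg)=g\,\cL f+f\,(Dg-ug_{\psi\psi})-2f_y\,g_\psi
\end{equation}
with $f=\theta^2$ and $g=e^E$. Together with $\lambda'\le0$ and \eqref{est:sigma}, it gives
\begin{align*}
\frac{\cL\Phi}\Phi-\frac{\cL(\theta^2)}{\theta^2}
&=DE-uE_{\psi\psi}-uE_\psi^2-\frac{4u_{yy}}\theta E_\psi\\
&\le-\frac{K|\lambda'|}{2\sqrt\lambda}+\frac K{y\psi^{2/3}}\Big(\frac{2uy}{9\psi}-1\Big)
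\le-\frac{K|\lambda'|}{2\sqrt\lambda}-\frac K{9y\sigma^2}.
\end{align*}
Since $K/2\ge3$ and $K/9\ge46A$, adding \eqref{est:theta} yields $\cL\Phi\le0$.\qed

\section{Positivity up to the wall: proof of Proposition \ref{prop:Hopf}}\label{sec:Hopf}

We use the weak Harnack inequality of Moser and Trudinger \cite{Moser,Trudinger}; see also \cite[Chapter VI]{Lieberman}. The form below is obtained from the one on standard cylinders by the usual finite chain of cylinders.

\begin{proposition}[Weak Harnack inequality]\label{prop:Harnack}
Let $I$ be a bounded open interval, $I'\subset I$ a compact interval, and $\Lambda\ge1$. Let $a,b$ be measurable functions on $(0,1)\times I$ with $\Lambda^{-1}\le a\le\Lambda$ and $|b|\le\Lambda$. If $f\ge0$ is locally Lipschitz and $f_t-(af_s)_s+bf_s\ge0$ weakly in $(0,1)\times I$, then
\[
\inf_{[1/4,1)\times I'}f\ge c\int_{1/16}^{1/8}\int_{I'}f\,ds\,dt,
\]
where $c>0$ depends only on $\Lambda$, $I$ and $I'$.
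\end{proposition}

Let $f,r,x_1$ be as in Proposition \ref{prop:Hopf}, and set
\[
t:=\frac{x-x_1}{r^4}\in[0,1),\qquad s:=\frac\psi{r^3},\qquad F:=\frac1r\int_r^{2r}f(x_1,y)\,dy .
\]
Since $\lambda$ is nonincreasing, $\lambda\le r$ for $t\ge0$. By \eqref{est:u}, $y^3/8\le\psi\le ry^2/2+y^3/6$ for $y\le4r$. As $\psi$ increases with $y$, we deduce that
\begin{equation}\label{est:dictionary}
\begin{aligned}
y\le r/4&\ \Rightarrow\ s<1/16, &\qquad r\le y\le2r&\ \Rightarrow\ 1/8\le s\le4,\\
s\le1/8&\ \Rightarrow\ y\le r, & s\le8&\ \Rightarrow\ y\le4r .
\end{aligned}
\end{equation}
Below, $c_1$ and $c_2$ are positive universal constants.

\medskip
\noindent\textit{First step: a lower bound on the streamline $s=1/8$.}
For $s\in I:=(1/16,8)$ we have $r/4\le y\le4r$. By \eqref{est:u}, the function $a:=u/r^2$ lies between $3/128$ and $12$ there, and $a_s=ru_y/u$ is bounded by a universal constant. Moreover $a_t\le0$, because $Dw=-2q\le0$. Since $f\ge0$ and $u_{yy}\ge0$, the inequality $\cL f\ge0$ implies
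\begin{equation}\label{eq:rescaled}
f_t\ge af_{ss}\qquad\text{in }(0,1)\times I .
\end{equation}

We first propagate an average of $f$ by testing against an eigenfunction, as in Kaplan's method \cite{Kaplan}. Let $I':=[1/10,5]$, and let $\chi$ be the sine arch of height $1$ which vanishes at the ends of $I'$. As $|I'|>\pi$, we have $\chi''\ge-\chi$. The function
\[
J(t):=\int_{I'}\frac{f\chi}a\,ds
\]
is continuous on $[0,1)$ and locally Lipschitz on $(0,1)$. By \eqref{eq:rescaled} and $a_t\le0$,
\[
J'\ge\int_{I'}f_{ss}\chi\,ds\ge\int_{I'}f\chi''\,ds\ge-12J ;
\]
the boundary terms in the integration by parts are nonnegative because $f\ge0$. Since $ds/a=dy/r$, \eqref{est:dictionary} gives $J(0)\ge c_1F$. Hence $\int_{I'}f\,ds\ge\frac3{128}e^{-12}c_1F$ for all $t\in[0,1)$. We now apply Proposition \ref{prop:Harnack} to \eqref{eq:rescaled}, with $b=a_s$, and obtain
\begin{equation}\label{est:lateral}
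f\ge c_2F\qquad\text{for }s=\tfrac18,\quad \tfrac14\le t<1 .
\end{equation}

\medskip
\noindent\textit{Second step: from this streamline to the wall.}
We work in the rectangle $1/4\le t<1$, $0\le s\le1/8$, in which $y\le r$. Let
\[
\Theta:=8s-1+24\big(t-\tfrac14\big).
\]
Wherever $\Theta\ge0$, the product rule \eqref{eq:product} and Proposition \ref{prop:sub} give
\[
\cL(\Phi\Theta)\le\Phi\,\Big(\frac{24}{r^4}-\frac3y\cdot\frac8{r^3}\Big)\le0 .
\]
Put $\delta:=c_2F/(18e^{2K}r^2)$ and $g:=f-\delta\Phi\Theta$. On $\{g<0\}$ we have $\Theta>0$, and thus $\cL g\ge0$. Furthermore $g\ge0$ on the parabolic boundary of the rectangle:
\begin{itemize}
\item for $t=1/4$, because $\Theta\le0$;
\item for $s=0$, because $\Phi=0$;
\item for $s=1/8$, by \eqref{est:lateral}, because $\Theta\le18$ and $\Phi\le e^{2K}r^2$.
\end{itemize}
By Lemma \ref{lem:max}, applied up to any $t<1$, $g\ge0$ in the rectangle. For $t\ge1/2$ we have $\Theta\ge5$, so that $f\ge5\delta\Phi\ge\delta y^2$. In view of \eqref{est:dictionary}, this holds for all $y\le r/4$. Proposition \ref{prop:Hopf} follows, with $c_0=c_2e^{-2K}/18$.\qed

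\appendix

\section{Proof of Lemma \ref{lem:cont}}\label{app}

By \eqref{est:lambda}, $\lambda$ is nonincreasing. Suppose that its limit at $x^*$ is positive. We show that the solution can be extended. The constants below depend on the solution, but not on $x<x^*$. From \eqref{est:u}, $u_y\ge0$ and $q\le Ay^2$ we get
\[
c\min(\psi,1)\le w\le C\min(\psi,1),\qquad\text{and}\qquad 0\le q\le C\psi\ \text{ for }\psi\le4 .
\]
Equation \eqref{eq:vM} is thus uniformly parabolic for $\psi\ge1/2$. The interior H\"older and Schauder estimates (see \cite{Lieberman}) bound each derivative of $w$ on $\{x^*/2\le x<x^*,\ \psi\ge1\}$.

Near the wall, let $0<\rho\le1$, and set $x=\rho^{3/2}t$, $\psi=\rho s$ and $w=\rho W$. Then
\[
W_t=\sqrt W\,W_{ss}-2\sqrt\rho,\qquad q_t=\sqrt W\,q_{ss}+\frac{W_{ss}}{2\sqrt W}\,q .
\]
For $1/4\le s\le4$, $W$ lies between two positive constants and $q=O(\rho)$. The same interior estimates bound the derivatives of $W$ for $1/2\le s\le2$ and $x\ge x^*/4$, uniformly in $\rho$. Applied to the second equation, they then give $q_s=O(\rho)$ for $s=1$ and $x\ge x^*/2$. So $q_\psi$ is bounded for $\psi\le1$, and so is $u_{yyy}=-uq_\psi$. Altogether, $u(x,\cdot)$ is bounded in $W^{3,\infty}(0,\infty)$ for $x^*/2\le x<x^*$.

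Since $Dw=-2q$ is bounded, $w$ converges uniformly in $\psi$ as $x\to x^*$, and $y=\int_0^\psi w^{-1/2}$ converges locally uniformly. Hence $u(x,\cdot)$ converges in $C^2_{\rm loc}([0,\infty))$ to a nondecreasing function $u_*\in W^{3,\infty}$, with
\[
u_*(0)=0,\qquad u_*'(0)>0,\qquad 0\le1-u_*''\le Ay^2,\qquad \lim_{y\to\infty}u_*=u_E(x^*).
\]
By \eqref{est:x*}, $u_E(x^*)>0$. So $u_*$ is admissible for the problem starting at $x^*$, and Proposition \ref{prop:Oleinik} provides a solution to the right of $x^*$. The functions $u,u_y,u_{yy}$ are continuous across $x=x^*$. So are $v$ and $u_x=-v_y$, by \eqref{eq:Dy}, since $0\le q\le Ay^2$ holds on both sides by Proposition \ref{prop:super}. This contradicts the maximality of $x^*$.\qed

\end{document}
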